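\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm,a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\uapp}{u_{\rm app}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Whitham equations for unstable Klein--Gordon wavetrains]{Nonlinear validation of the Whitham equations for smooth modulations of unstable Klein--Gordon wavetrains}
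\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the validity of Whitham's modulation theory for the real nonlinear Klein--Gordon equation, with general nonlinearity and waves of arbitrary amplitude. In one space dimension we prove that every smooth solution of the averaged equation is followed, to all orders, by exact solutions on any compact part of a convex domain of definition. We only require the period of the waves to depend regularly on their energy. The modulation need not be analytic, the waves need not be spectrally stable, and the averaged equation may be hyperbolic or elliptic. For superluminal waves the result extends to the whole line when the modulation is localized and hyperbolic, and to every dimension, either locally or under spherical symmetry. The exact solutions come from a correction of the Cauchy data that is smaller than every power of the wavelength. The main tool is a Morawetz multiplier with oscillating coefficients. It gives the linearized operator a right inverse of polynomial size, even when its Cauchy problem amplifies errors exponentially.
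\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of nonlinear dispersive equations often look, near each point, like a periodic traveling wave whose parameters drift over many wavelengths. Whitham's averaging method \cite{W65} predicts this drift. We ask here whether the prediction is realized by exact solutions, for the equation that has served as the model problem of the theory since \cite{W65,Luke} and \cite[Chapter~14]{W74}, namely
\begin{equation}\label{KG}
\eps^2\,\Box u+f(u)=0,\qquad \Box=\pa_t^2-\Delta_x,\qquad z=(t,x)\in\R\times\R^d.
\end{equation}
The unknown $u$ is real, $f\in C^\infty(\R)$, and $\eps>0$ is the ratio of the wavelength to the scale of the modulation.

Periodic traveling waves of \eqref{KG} have the form $U(m,\phi/\eps)$, with $\phi=\omega t-k\cdot x$ and $m=\omega^2-|k|^2$. They are called superluminal if $m>0$ and subluminal if $m<0$. In a modulated wavetrain the linear phase is replaced with a solution $\phi$ of a quasilinear equation, recalled in \eqref{Wh}, and $m=\phi_t^2-|\pa_x\phi|^2$ becomes a function of $z$. The validity problem is the following. Given a smooth solution $\phi$, are there solutions of \eqref{KG} such that
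\begin{equation}\label{goal}
u^\eps(z)=U\big(m(z),\phi(z)/\eps\big)+O(\eps)
\end{equation}
on a region independent of $\eps$, hence over a number of periods of order $1/\eps$?

At the spectral level the meaning of averaged equations is well understood: they govern long-wave perturbations of a single periodic wave. See for instance \cite{Serre,BNR,KR} and, for \eqref{KG}, \cite{JMMP14}. Nonlinear results for conservative equations mostly concern waves generated by a gauge symmetry, for which the oscillation can be factored out. For Schr\"odinger equations, \cite{DS,BKS} work with analytic modulations and \cite{Grenier,BKZ} with Sobolev modulations of stable waves. A model problem, proposed as a step towards general periodic waves, is treated in \cite{DSS}. For equations of the form \eqref{KG}, Buckingham and Miller \cite{BM} obtain modulated wavetrains of the sine-Gordon equation by inverse scattering, for short times and a class of analytic data. When $f$ is a large odd power and $d\geq4$, Shao, Wei and Zhang \cite{SWZ} have recently built solutions that follow particular analytic self-similar modulations and blow up.

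There is a serious obstacle to going further: the waves of \eqref{KG} are usually unstable. For the sine-Gordon equation all superluminal waves are spectrally unstable, even those whose averaged equation is hyperbolic \cite{JMMP13}. For power nonlinearities, Lebeau \cite{Lebeau} constructed modulated expansions and showed that parametric resonance destabilizes them; see also \cite{Metivier}. Errors may thus be amplified by a factor $e^{ct/\eps}$, whereas the formal theory of a smooth modulation only makes them $O(\eps^\infty)$. As far as we know, all previous justifications in an unstable regime rely on analyticity to make up the difference.

Our goal is to show that the answer is nevertheless positive, with neither analyticity nor stability. When $d=1$, every smooth solution of the averaged equation on a convex domain gives rise to exact solutions satisfying \eqref{goal} on any compact subset. No smallness of the amplitude, of the modulation or of the time interval is needed, so that hyperbolic modulations are followed up to any time before breaking. Moreover, every expansion to all orders is the asymptotic expansion of exact solutions. For superluminal waves we prove the same on the whole line, for localized hyperbolic modulations, and in higher dimension.

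Two restrictions should be kept in mind. First, these are shadowing results. The Cauchy data of $u^\eps$ are not prescribed: they are selected within $O(\eps^\infty)$ of those of the expansion. In the presence of an exponential instability one cannot expect all such data to work. Second, when $d\geq2$ our result holds on large domains only under spherical symmetry, and is local otherwise.

On the technical side, we never solve the linearized Cauchy problem. We prove instead that the linearized operator $L$ satisfies $\|v\|_{L^2}\leq C\eps^{-2}\|Lv\|_{L^2}$ when $v$ has compact support in space and time. By duality this gives a right inverse, as in the theory of operators of real principal type \cite{DH}. The estimate comes from a multiplier in the spirit of Morawetz \cite{Morawetz}, directed along the phase fronts. Such a multiplier differentiates the oscillating potential, which produces a large term without sign. We cancel this term by an oscillating reparametrization of the phase, using the classical action of vector fields of the circle on Hill operators \cite{LP}. This controls everything except long waves, and for those we show that the limiting equation is the linearized averaged equation. In this last step we adapt to variable coefficients the algebra of the spectral validations \cite{BNR,KR}: the first corrector is a derivative of the profile with respect to its parameter, and the two coordinates along a Jordan chain are scaled differently. The use of the phase as a time variable, together with a periodic frame, also appears in \cite{SWZ}.

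Section~\ref{s:formal} contains the formal theory, which is classical \cite{Luke,Lebeau} but which we need regardless of the type of the averaged equation. Section~\ref{s:tools} develops the linear tools and the nonlinear iteration. The main results, Theorems~\ref{th:1d}, \ref{th:multi} and~\ref{th:line}, are stated and proved in Section~\ref{s:main}. The last section lists some remaining questions.

\medskip
\noindent\textbf{Notation.} We write $Q$ for the Minkowski form on covectors, and $Q(a,b)=a_tb_t-\pa_xa\cdot\pa_xb$ for its value on the differentials of two functions. We set $\nabla=(\pa_t,-\pa_x)$, so that $\Box=\dv\nabla$. The average over $\theta\in(0,1)$ is $\av{\cdot}$. The $L^2$ norm and scalar product in space and time are $\|\cdot\|$ and $(\cdot,\cdot)$. Repeated indices are summed from $1$ to $d$. A \emph{two-scale function} is a smooth function of $(\eps,z,\theta)$, with $\eps\in[0,1]$, that is $1$-periodic in $\theta$. For such functions, $O(\eps^n)$ means $\eps^n$ times a two-scale function. Finally $O(\eps^\infty)$ means $O(\eps^n)$ for all $n$.

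\section{Formal derivation of modulated wavetrains}\label{s:formal}

\subsection{Periodic profiles}

Let $\nu$ be either $0$ or a period of $f$; the second case covers kink trains. Our only assumption on the waves is that
\begin{equation}\label{A}
\begin{array}{c}
\text{$U(m,\theta)$ is smooth on $I\times\R$, where $I\subset\R\setminus\{0\}$ is an open interval,}\\[2pt]
mU''+f(U)=0,\qquad U(m,\theta+1)=U(m,\theta)+\nu,\qquad U'(m,\cdot)\not\equiv0 .
\end{array}\tag{A}
\end{equation}
Here $U'=\pa_\theta U$, and a dot will denote $\pa_m$. By rescaling, any periodic orbit of $Z''\pm f(Z)=0$ at which the period has nonzero derivative with respect to the energy belongs to such a family, with $m=\pm(\text{period})^{-2}$. This includes all waves of the sine-Gordon equation, and all waves for $f(u)=u+u^3$ or $f(u)=u^\ell$ with $\ell\geq3$ odd.

We set $J(m)=\av{(U')^2}>0$. After shifting $U(m,\cdot)$ by a primitive of $-\av{U'\dot U}/J$, we may and do assume that
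\begin{equation}\label{N}
\av{U'\dot U}=0.\tag{N}
\end{equation}
When $d=1$, exchanging $t$ and $x$ changes $(f,m)$ into $(-f,-m)$. Hence we take $I\subset(0,\infty)$ unless otherwise stated.

We shall need to invert two operators on $1$-periodic functions,
$$
\cL=m\pa_\theta^2+f'(U),\qquad \cK=\tfrac12\pa_\theta^3+2p_0\pa_\theta+p_0',\qquad\text{where}\quad p_0=f'(U)/m .
$$

\begin{lemma}\label{l:kernel}
We have
\begin{equation}\label{jordan}
\cL U'=0,\qquad \cL\dot U=-U'',\qquad \av{U'\dot U'-U''\dot U}=\dot J,\qquad J+2m\dot J\neq0 .
\end{equation}
The periodic kernel of $\cL$ is spanned by $U'$, and that of $\cK$ by $(U')^2$.
\end{lemma}

\begin{proof}
The first two identities follow by differentiating the profile equation, and the third by integrating by parts. Thus $\zeta=\theta U'+2m\dot U$ solves $\cL\zeta=0$ on $\R$, and $\zeta(\theta+1)=\zeta(\theta)+U'(\theta)$. So $(U',\zeta)$ is a basis of solutions, and only multiples of $U'$ are periodic. The Wronskian $U'\zeta'-U''\zeta$ is a nonzero constant, and its average is $J+2m\dot J$. Finally $(U')^2$, $U'\zeta$, $\zeta^2$ form a basis of solutions of $\cK\beta=0$ on $\R$, and only multiples of the first are periodic.
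\end{proof}

Since $\cL$ is symmetric and $\cK$ is skew-symmetric, the range of each is the orthogonal of its kernel. When solving $\cL V=g$ or $\cK\beta=g$ we always choose the solution orthogonal to the kernel. It depends smoothly on parameters and vanishes when $g$ does.

\subsection{Averaged equation}

From now on $\phi$ is a smooth function on an open set $\Omega\subset\R^{1+d}$ such that $m=Q(\phi,\phi)$ takes values in $I$ and
\begin{equation}\label{Wh}
\dv\big(J(m)\nabla\phi\big)=0 .
\end{equation}
When $d=1$, in terms of $\omega=\phi_t$ and $k=-\phi_x$, this is Whitham's system
$$
\pa_tk+\pa_x\omega=0,\qquad \pa_t(J\omega)+\pa_x(Jk)=0 .
$$
The functions $U$, $J$ and their derivatives are henceforth evaluated at $m(z)$. The linearization of \eqref{Wh} is the symmetric operator
$$
W\varphi=\dv\big(J\nabla\varphi+2\dot J\,Q(\phi,\varphi)\nabla\phi\big).
$$
At a covector $\xi_0\,d\phi+\xi'$ with $Q(d\phi,\xi')=0$, its principal symbol is, up to sign,
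\begin{equation}\label{symbol}
m(J+2m\dot J)\,\xi_0^2-J\,|Q(\xi',\xi')| .
\end{equation}
By Lemma~\ref{l:kernel}, $W$ is therefore either elliptic, or strictly hyperbolic with respect to the level sets of $\phi$.

\begin{lemma}\label{l:W}
The only compactly supported distribution $\alpha$ with $W\alpha=0$ is $\alpha=0$. If $K\subset\Omega$ is compact and $g$ is smooth near $K$, then $W\varphi=g$ has a smooth solution near $K$.
\end{lemma}

\begin{proof}
We use the following theorem of Duistermaat and H\"ormander, see \cite{DH} or \cite[Theorem~26.1.7]{Hor}. Suppose that a differential operator has a real principal symbol and that no complete bicharacteristic stays over the compact set $K$. Then the distributions supported in $K$ and annihilated by its adjoint are smooth, and any smooth right-hand side orthogonal to them admits a smooth solution near $K$.

This applies to $W$. In the elliptic case there is no bicharacteristic. In the hyperbolic case $\xi_0\neq0$ at every nonzero root of \eqref{symbol}, so that the derivative of $\phi$ along the bicharacteristic flow on the cosphere bundle is bounded away from zero over $K$.

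It remains to see that a smooth compactly supported solution $\alpha$ vanishes. Otherwise, take a point of $\supp\alpha$ where $\phi$ is minimal. Then $\alpha$ vanishes on one side of the level set through this point. So it vanishes near the point, by local uniqueness in the strictly hyperbolic Cauchy problem \cite[Section~23.2]{Hor} or by unique continuation for real elliptic operators of second order \cite[Section~17.2]{Hor}. This is a contradiction.
\end{proof}

\subsection{Expansions to all orders}

Inserting $u=\cU(\eps,z,\Phi/\eps)$ in \eqref{KG} gives the value at $\theta=\Phi/\eps$ of
$$
\cR(\Phi,\cU)=Q(\Phi,\Phi)\,\cU_{\theta\theta}+\eps\big(2Q(\Phi,\cU_\theta)+\cU_\theta\,\Box\Phi\big)+\eps^2\Box\,\cU+f(\cU).
$$

\begin{definition}
An \emph{expansion along $\phi$} is a function $\cU=U(m(z),\theta)+O(\eps)$ such that $\cR(\phi,\cU)=O(\eps^\infty)$. The associated approximate solution is $\uapp(z)=\cU(\eps,z,\phi(z)/\eps)$. When $d=1$, an expansion on a time strip is \emph{localized} if, for some $R$, on each of the sets $\{\pm x>R\}$ the phase $\phi$ is affine and $\cU=U(m,\theta)$.
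\end{definition}

\begin{proposition}\label{p:formal}
An expansion along $\phi$ exists near any compact set $K\subset\Omega$. If $\Omega$, $K$ and $\phi$ are invariant under spatial rotations, it may be chosen invariant.

Assume now that $d=1$, that $\Omega=(T_-,T_+)\times\R$, that $\phi$ is affine on each of the sets $\{\pm x>R\}$, and that $W$ is strictly hyperbolic with respect to $t$. Then a localized expansion exists near any strip $K=[T_1,T_2]\times\R\subset\Omega$.
\end{proposition}

\begin{proof}
The average $\av{f(\cU)\cU_\theta}$ equals $\int_0^\nu f$. This is zero, as one sees by taking $\cU=U$. Integrating by parts in $\theta$, we deduce that
\begin{equation}\label{action}
\av{\cR(\Phi,\cU)\,\cU_\theta}=\eps\dv\cJ,\qquad \cJ=\av{\cU_\theta\,(\cU_\theta\nabla\Phi+\eps\nabla\cU)}.
\end{equation}
We work near a fixed compact neighborhood of $K$. We construct by induction on $n\geq1$ polynomials $\Phi$, $\cU$ in $\eps$ such that $\cR=O(\eps^n)$ and $\dv\cJ=O(\eps^n)$. For $n=1$ we take $(\phi,U)$ and use \eqref{Wh}.

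Assume the claim at rank $n$, and let $R_n$ be the coefficient of $\eps^n$ in $\cR$. By \eqref{action}, $\av{R_nU'}=0$. We solve $\cL V=-R_n$ and add $\eps^nV$ to $\cU$. Then $\cR=O(\eps^{n+1})$ and $\dv\cJ=\eps^ng+O(\eps^{n+1})$ for some $g(z)$. Next we add $\eps^n\varphi$ to $\Phi$ and $2\eps^nQ(\phi,\varphi)\dot U$ to $\cU$. By \eqref{jordan} this does not change $\cR$ at order $\eps^n$, while it changes $g$ into $g+W\varphi$. Lemma~\ref{l:W} completes the induction.

For $n=1$ we have $g=0$, and we take $\varphi=0$. Indeed, by \eqref{N}, the coefficient of $\eps$ in $\cJ$ is $2\av{U'V'}\nabla\phi$, and
$$
\av{U'V'}=\av{V\cL\dot U}=-\av{\dot UR_1}=-2Q(\phi,m)\av{\dot U\dot U'}-\av{\dot UU'}\Box\phi=0 .
$$
Borel's lemma now gives smooth $\Phi=\phi+\eps^2\tilde\Phi$ and $\cU$ with $\cR(\Phi,\cU)=O(\eps^\infty)$. Then $\cU(\eps,z,\theta+\eps\tilde\Phi)$ is an expansion along $\phi$.

In the invariant case we average each $\varphi$ over rotations. In the last case we work on a slightly larger closed strip, where the characteristic speeds of $W$ are bounded by some $c$, and we solve for $\varphi$ with zero Cauchy data at $t=T_1$. By induction all corrections are supported in $\{|x|\leq R+c|t-T_1|\}$.
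\end{proof}

\section{Analytic framework}\label{s:tools}

In this section $\cU$ is an expansion along $\phi$ on an open set $\Omega'\subset\Omega$, and
$$
L=\eps^2\Box+q,\qquad q=f'(\uapp).
$$
A two-scale function and its value at $\theta=\phi(z)/\eps$ are denoted by the same letter. Accordingly $L$ acts on two-scale functions, with $\eps\pa_z$ replaced by $\eps\pa_z+(\pa_z\phi)\pa_\theta$ and $q$ by $f'(\cU)$. Differentiating $\cR(\phi,\cU)$ in $\theta$ gives
\begin{equation}\label{transl}
L\,\cU_\theta=O(\eps^\infty).
\end{equation}

\subsection{Comoving coordinates}

We call \emph{comoving coordinates} a diffeomorphism $z\mapsto(s,y)$ onto an open subset of $\R\times\R^d$ such that $s=\phi$ and $Q(\phi,y^j)=0$ for all $j$.

\begin{lemma}\label{l:coord}
Comoving coordinates exist near any $z_0\in\Omega$, with $y(z_0)=0$. They exist on all of $\Omega$ if $\Omega$ is convex and either $d=1$, or $\Omega$ and $\phi$ are invariant under spatial rotations. In the last case they commute with rotations.
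\end{lemma}

\begin{proof}
The field $\nabla\phi$ is transverse to the level sets of $\phi$, so that locally we may take for $y$ a system of first integrals. For the global statements, note that $|\phi_t|>|\pa_x\phi|$. Say $\phi_t>0$; otherwise replace $\phi$ with $-\phi$ in the formulas for $y$.

If $d=1$, equation \eqref{Wh} allows us to define $y$ by $dy=J(\phi_x\,dt+\phi_t\,dx)$. Then $Q(\phi,y)=0$, and the Jacobian of $(s,y)$ is $Jm>0$. The function $\phi$ is strictly monotone along timelike and null segments, and $y$ is strictly monotone along spacelike segments. Hence $(s,y)$ is injective.

In the invariant case we set
$$
y=x\Big(d\int_0^1(J\phi_t)(t,\tau x)\,\tau^{d-1}\,d\tau\Big)^{1/d}.
$$
This map is smooth, and $(s,y)$ is a local diffeomorphism near the axis. With $r=|x|$, equation \eqref{Wh} shows that the differential of $|y|^d/d$ is $Jr^{d-1}(\phi_r\,dt+\phi_t\,dr)$. So the previous argument applies in the half-plane of the variables $(t,r)$.
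\end{proof}

Assume that such coordinates are given. Define $\mu>0$ by $m\,dz=\mu^2\,ds\,dy$, and set $\gamma^{ij}=-Q(y^i,y^j)/m$, which is a positive definite matrix. With $\pa_j=\pa_{y^j}$,
$$
\Box=m\mu^{-2}\big(\pa_s\,\mu^2\pa_s-\pa_i\,\mu^2\gamma^{ij}\pa_j\big).
$$
Therefore $Pw:=m^{-1}\mu\,L(w/\mu)$ is given by
\begin{equation}\label{P}
P=H-\eps^2\pa_i\gamma^{ij}\pa_j,\qquad H=D^2+p,\qquad D=\eps\pa_s,
\end{equation}
where $p=f'(\cU)/m+O(\eps^2)$ is a two-scale function, equal to $p_0$ at $\eps=0$. On two-scale functions $D$ acts as $\pa_\theta+\eps\pa_s$, and $\pa_j$ does not involve $\pa_\theta$. In particular, all their derivatives with respect to $D$ and $\pa_y$ are locally bounded uniformly in $\eps$. By \eqref{transl},
\begin{equation}\label{Psi}
H\Psi=O(\eps^2),\qquad\text{where}\quad\Psi=\mu\,\cU_\theta .
\end{equation}
Integrals of functions called $w$ are taken with respect to $ds\,dy$.

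\subsection{An oscillating multiplier}

Commuting $\pa_k$ with $P$ produces the term $\pa_kp$, which is of order $1$, whereas the useful terms carry a factor $\eps^2$. The next lemma removes it.

\begin{lemma}\label{l:beta}
For $k=1,\dots,d$ there is a two-scale function $\beta_k=\beta_k^0+\eps\beta_k^1$ such that
$$
B_k[\beta_k]=O(\eps^2),\qquad\text{where}\quad B_k[\beta]=\pa_kp+\tfrac12D^3\beta+2p\,D\beta+\beta\,Dp .
$$
The term $\beta_k^0$ does not depend on the choice of the expansion. Both $\beta_k$ and $B_k[\beta_k]$ vanish on any open set of $z$ on which $\pa_kp\equiv0$.
\end{lemma}

\begin{proof}
For any $\beta$, direct expansion gives the identity between operators
$$
H\big(\pa_k+\beta D-\tfrac12(D\beta)\big)=\big(\pa_k+\beta D+\tfrac32(D\beta)\big)H-B_k[\beta].
$$
Let $Z=\pa_k\Psi+\beta D\Psi-\frac12(D\beta)\Psi$. By \eqref{Psi},
\begin{equation}\label{HZ}
HZ=-B_k[\beta]\Psi+O(\eps^2).
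\end{equation}
Since $ZH\Psi-\Psi HZ=D(ZD\Psi-\Psi DZ)$, it follows that
\begin{equation}\label{solv}
\av{B_k[\beta]\Psi^2}=\eps\,\pa_s\av{ZD\Psi-\Psi DZ}+O(\eps^2).
\end{equation}
Taking $\beta=0$ and $\eps=0$ gives $\av{(U')^2\pa_kp_0}=0$. So we may solve $\cK\beta_k^0=-\pa_kp_0$, and then $B_k[\beta_k^0]=\eps B^1+O(\eps^2)$ for some $B^1(z,\theta)$.

Now take $\beta=\beta_k^0$. By \eqref{HZ}, $Z|_{\eps=0}$ lies in the periodic kernel of $\cL$, hence is proportional to $\Psi|_{\eps=0}$. Thus $ZD\Psi-\Psi DZ=O(\eps)$, and \eqref{solv} gives $\av{(U')^2B^1}=0$. It remains to solve $\cK\beta_k^1=-B^1$. The last two claims are clear from the construction.
\end{proof}

To a smooth vector field $h=h(y)$, independent of $s$, we associate $\beta=h^k\beta_k$, $B=h^kB_k[\beta_k]=O(\eps^2)$, and the multiplier
$$
M=h^k\pa_k+\tfrac12(\pa_kh^k)+\beta D-\tfrac12(D\beta).
$$

\begin{lemma}\label{l:mult}
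For real $w\in C_c^\infty(\Omega')$,
\begin{equation}\label{mult}
\frac{2}{\eps^2}(Pw,Mw)=\int\cC(\pa_yw)+\int\gamma^{ij}\pa_iw\,\Big[w\,\pa_j(\pa_kh^k-D\beta)+2\,\pa_j\beta\,Dw\Big]-\int\frac{B}{\eps^2}\,w^2,
\end{equation}
where
$$
\cC(\eta)=2\gamma^{ij}\,\pa_jh^k\,\eta_i\eta_k-h^k\big(\pa_k\gamma^{ij}+2\gamma^{ij}D\beta_k+\eps\beta_k\pa_s\gamma^{ij}\big)\eta_i\eta_j .
$$
\end{lemma}

\begin{proof}
Write $M=M_1+M_2$ with $M_1=h^k\pa_k+\frac12(\pa_kh^k)$. The operator $M_1$ is skew-symmetric and commutes with $D$, so that $2(Hw,M_1w)=-\int h^k\pa_kp\,w^2$. Integrating by parts, we find
$$
2(D^2w,M_2w)=-\tfrac12\int(D^3\beta)\,w^2,\qquad 2(pw,M_2w)=-\int(2pD\beta+\beta Dp)\,w^2 ;
$$
in the first identity the two terms in $(D\beta)(Dw)^2$ cancel. Hence $2(Hw,Mw)=-\int Bw^2$.

The rest of $2(Pw,Mw)$ is $\eps^2$ times the integral of
\begin{align*}
2\gamma^{ij}\pa_iw\,\pa_j(Mw)={}&2\gamma^{ij}\pa_jh^k\,\pa_iw\,\pa_kw+\gamma^{ij}\big(h^k\pa_k+\beta D+(\pa_kh^k)-(D\beta)\big)(\pa_iw\,\pa_jw)\\
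&+\gamma^{ij}\pa_iw\,\big[w\,\pa_j(\pa_kh^k-D\beta)+2\pa_j\beta\,Dw\big].
\end{align*}
An integration by parts in the second term gives \eqref{mult}.
\end{proof}

We shall use $h=e^{\lambda|y|^2}y$ with $\lambda\geq0$. Suppose that $\lambda=0$ or that $\eta$ is parallel to $y$. Then $\pa_jh^k\eta_k=e^{\lambda|y|^2}(1+2\lambda|y|^2)\eta_j$. So, on a given compact set and for small $\eps$,
\begin{equation}\label{pos}
\cC(\eta)\geq e^{\lambda|y|^2}\big(c_0(1+2\lambda|y|^2)-C_0|y|\big)|\eta|^2,
\end{equation}
where $c_0>0$ and $C_0$ depend neither on $\lambda$ nor on the choice of the expansion.

\subsection{Long waves}

Identity \eqref{mult} will bound $\pa_yw$ in terms of $w$. To bound $w$ itself we use the averaged equation.

\begin{lemma}\label{l:test}
For $\varphi\in C_c^\infty(\Omega')$ there is a two-scale function $\Xi$, supported over $\supp\varphi$, such that
$$
L\,\Xi=\eps^2\,\frac{W\varphi}{J}\,U'+O(\eps^3).
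$$
\end{lemma}

\begin{proof}
By \eqref{transl}, $L(\varphi\,\cU_\theta)=2\eps Q(\phi,\varphi)U''+O(\eps^2)$. So, by \eqref{jordan}, the function $X=\varphi\,\cU_\theta+2\eps Q(\phi,\varphi)\dot U$ satisfies $LX=\eps^2g+O(\eps^3)$ for some $g(z,\theta)$. Set $\tilde\nabla=\eps\nabla+(\nabla\phi)\pa_\theta$. Green's formula reads
$$
\av{\cU_\theta\,LX-X\,L\cU_\theta}=\eps\dv\av{\cU_\theta\tilde\nabla X-X\tilde\nabla\cU_\theta}.
$$
The average on the right-hand side is
$$
\eps J\nabla\varphi+2\eps\,Q(\phi,\varphi)\av{U'\dot U'-\dot UU''}\nabla\phi+O(\eps^2).
$$
Hence $\av{gU'}=W\varphi$, by \eqref{jordan} and \eqref{transl}. We solve $\cL V=(W\varphi/J)U'-g$ and set $\Xi=X+\eps^2V$.
\end{proof}

\begin{proposition}\label{p:compact}
Let $K'\subset\Omega'$ be such that $K'\cap\{|y|\leq r\}$ is compact for every $r$. Assume that $W\alpha=0$ has no nonzero solution in $L^2_{\rm loc}(\Omega')$ supported in $K'$. Let $\eps=\eps_n\to0$, and let $w_n$ be smooth functions supported in $K'$ such that, in $L^2_{\rm loc}$,
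$$
w_n,\ Dw_n,\ \pa_yw_n\ \text{ are bounded}\qquad\text{and}\qquad\eps^{-2}Pw_n\to0 .
$$
Then $w_n\to0$ in $L^2_{\rm loc}$.
\end{proposition}

\begin{proof}
It suffices to prove convergence along a subsequence of any subsequence. Set $v_n=w_n/\mu$. We may assume that $v_nU'(m,\phi/\eps)/J$ converges weakly in $L^2_{\rm loc}$ to some $\alpha$, supported in $K'$. With $\Xi$ as in Lemma~\ref{l:test},
$$
\int\alpha\,W\varphi\,dz=\lim\ \eps^{-2}\int v_n\,L\Xi\,dz=\lim\ \eps^{-2}\int\Xi\,Lv_n\,dz=0 .
$$
Thus $W\alpha=0$, and so $\alpha=0$.

To obtain strong convergence, fix $\chi\in C_c^\infty(\R^d)$ and set $w=\chi(y)w_n$. This function is supported in a fixed compact set, and we extend it by zero in the variables $(s,y)$. Let $\cY=L^2(\R_s;H^{-1}(\R_y^d))$. Multiplication by a two-scale function, cut off outside a neighborhood of this compact set, is bounded on $\cY$ uniformly in $\eps$. By \eqref{P},
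$$
Hw=\chi\,Pw_n+\eps^2\chi\,\pa_i(\gamma^{ij}\pa_jw_n)=O_\cY(\eps^2).
$$
Since $U'$ and $U''$ have no common zero, $\Lambda=\Psi^2+(D\Psi)^2$ is locally bounded below for small $\eps$. Define
$$
a=\frac{\Psi w+D\Psi\,Dw}{\Lambda},\qquad b=\Psi Dw-wD\Psi,\qquad\text{so that}\quad w=a\Psi-\frac{D\Psi}{\Lambda}\,b .
$$
Both $a$ and $b$ are bounded in $L^2$. Using \eqref{Psi}, we compute
$$
Db=\Psi Hw-wH\Psi=O_\cY(\eps^2),\qquad Da=\frac{(1-p)\big(\Psi^2-(D\Psi)^2\big)}{\Lambda^2}\,b+O_\cY(\eps^2).
$$
As $b$ has compact support, integrating the first equation in $s$ gives $b=O_\cY(\eps)$. The second equation then shows that $\pa_sa$ is bounded in $\cY$.

A sequence with fixed compact support that is bounded in $L^2$, and whose $s$-derivative is bounded in $\cY$, is relatively compact in $\cY$. Indeed the contribution of high frequencies, first in $y$ and then in $s$, is uniformly small. So along a subsequence $a\to a_\infty$ in $\cY$, with $a_\infty\in L^2$, and $w-a_\infty\Psi\to0$ in $\cY$.

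We multiply the last convergence by $U'/(\mu J)$. Since $(U')^2(m,\phi/\eps)/J$ tends to $1$ weakly-$*$ in $L^\infty_{\rm loc}$, we get $a_\infty=\chi\alpha=0$. Thus $w\to0$ in $\cY$. As $w$ is bounded in $L^2_sH^1_y$, it tends to $0$ in $L^2$.
\end{proof}

\subsection{From a priori bounds to exact solutions}

Duality only gives a right inverse of $L$ on $L^2$. To handle the nonlinear terms we replace it, at very high frequencies, with the free propagator.

\begin{proposition}\label{p:nonlin}
Let $K$, $K'$ be compact subsets of $\Omega'$, or closed time strips if the expansion is localized, with $K$ in the interior of $K'$. Assume that, for some $N\geq2$ and all small $\eps$,
\begin{equation}\label{apriori}
\|v\|\leq C\eps^{-N}\|Lv\|\qquad\text{for all $v\in C_c^\infty$ supported in $K'$.}
\end{equation}
Then for small $\eps$ there are smooth solutions $u^\eps$ of \eqref{KG} on a fixed neighborhood of $K$ such that
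\begin{equation}\label{close}
\|\pa_z^\kappa(u^\eps-\uapp)\|_{L^2(K)\cap L^\infty(K)}=O(\eps^\infty)\qquad\text{for every multi-index $\kappa$.}
\end{equation}
If $K$, $K'$, $\phi$ and $\cU$ are invariant under spatial rotations, it suffices to know \eqref{apriori} for invariant $v$, and $u^\eps$ is then invariant.
\end{proposition}

\begin{proof}
For $F\in L^2$, let $S_0F$ be the element of the closure of $\{Lv\}$, with $v$ as in \eqref{apriori}, such that $(S_0F,Lv)=(F,v)$ for all such $v$. It exists by the Riesz theorem. The map $S_0$ is linear with norm at most $C\eps^{-N}$, and $LS_0F=F$ in the interior of $K'$. In the invariant case we use only invariant functions, cutoffs and mollifiers. The last identity still holds, since an invariant distribution is determined by its values on invariant test functions.

Fix a cutoff $\chi$ equal to $1$ near $K$ and supported in the interior of $K'$. Cut $q$ off outside $K'$, so that $|\pa^\kappa q|\leq C_\kappa\eps^{-|\kappa|}$ on $\R^{1+d}$. For strips, both cutoffs depend on $t$ only. Let $\Sigma$ be a bounded time slab containing a neighborhood of $K'$. We set
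$$
\delta=\eps^{N+2},\qquad\|F\|_k=\|F(\delta\,\cdot)\|_{H^k(\Sigma/\delta)} .
$$
Let $\Pi$ be the convolution with $\rho_\delta=\delta^{-1-d}\rho(\cdot/\delta)$, where $\rho\in C_c^\infty$ has integral $1$, and let $G$ be the retarded inverse of $\Box$. For $F$ supported in $\supp\chi$, define
$$
SF=\Pi S_0F+\eps^{-2}G(1-\Pi)F,\qquad EF=[q,\Pi]S_0F+\eps^{-2}q\,G(1-\Pi)F .
$$
For small $\eps$ we have $LSF=F+EF$ on $\supp\chi$.

Clearly $\|\Pi v\|_{k+1}\leq C_k\|v\|_0$. The kernel of $[q,\Pi]$ is $(q(z)-q(z'))\rho_\delta(z-z')$, whence $\|[q,\Pi]v\|_{k+1}\leq C_k\delta\eps^{-1}\|v\|_0$. By the energy inequality, $G$ is bounded from $L^2(\Sigma)$ to $H^1(\Sigma)$, and it commutes with derivatives. By Taylor's formula $1-\Pi=\delta\sum_{j=0}^d\pa_{z_j}\Pi_j$, where each $\Pi_j$ is a convolution with a measure of mass $O(1)$ supported in $\{|z|\leq C\delta\}$. Together these two facts give $\|G(1-\Pi)F\|_{k+1}\leq C_k\delta\|F\|_k$. Therefore
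\begin{equation}\label{SE}
\|SF\|_{k+1}\leq C_k\eps^{-N}\|F\|_k,\qquad\|EF\|_{k+1}\leq C_k\,\eps\,\|F\|_k .
\end{equation}

Let $r_\eps=\eps^2\Box\uapp+f(\uapp)$ and $\cN(v)=f(\uapp+v)-f(\uapp)-f'(\uapp)v$. Then $u^\eps=\uapp+SF$ solves \eqref{KG} where $\chi=1$ as soon as
\begin{equation}\label{fix}
F=-\chi\big(r_\eps+EF+\cN(SF)\big).
\end{equation}
We have $\|\chi r_\eps\|_k=O(\eps^\infty)$ for all $k$. Either $\uapp$ is bounded or $f$ is periodic, and the derivatives of $\uapp(\delta\,\cdot)$ are bounded. For $k>(d+1)/2$ the space $H^k(\Sigma/\delta)$ is an algebra, with constants independent of $\delta$. Hence, if $\|v\|_k\leq1$ and $\|\tilde v\|_k\leq1$,
$$
\|\chi(\cN(v)-\cN(\tilde v))\|_k\leq C_k(\|v\|_k+\|\tilde v\|_k)\,\|v-\tilde v\|_k .
$$
Fix one such $k$. For small $\eps$, the right-hand side of \eqref{fix} is a contraction of the ball of radius $2\|\chi r_\eps\|_k$. This gives a solution with $\|F\|_k=O(\eps^\infty)$. Since $S$ and $E$ gain one derivative in \eqref{SE}, induction in \eqref{fix} shows that $\|F\|_j$ is finite and $O(\eps^\infty)$ for every $j$. The same holds for $SF$, and \eqref{close} follows.
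\end{proof}

\section{Nonlinear validation of the averaged equation}\label{s:main}

\subsection{One-dimensional case}

We begin with Whitham's original setting. Here $m$ may have either sign.

\begin{theorem}\label{th:1d}
Let $d=1$, and let $U$ satisfy \eqref{A} and be normalized by \eqref{N}. Let $\phi$ be a smooth solution of \eqref{Wh} on a convex open set $\Omega$, and let $K\subset\Omega$ be compact. Then for all sufficiently small $\eps$ there is a smooth solution $u^\eps$ of \eqref{KG} near $K$ such that
\begin{equation}\label{main}
\sup_K\Big(\big|u^\eps-U(m,\phi/\eps)\big|+\big|\eps\,\pa_zu^\eps-U'(m,\phi/\eps)\,\pa_z\phi\big|\Big)\leq C\eps .
\end{equation}
More precisely, for any expansion along $\phi$ near $K$, one may choose $u^\eps$ so that \eqref{close} holds.
\end{theorem}

For the sine-Gordon equation this covers all four families of waves, three of which are unstable \cite{JMMP13}. When $K$ is a truncated backward light cone, $u^\eps$ is the solution of a Cauchy problem whose data differ from those of $\uapp$ by $O(\eps^\infty)$ in every $C^k$ norm. Thus a correction that is invisible at every order of the expansion is enough to suppress the instability throughout $K$.

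\begin{proof}
We may assume that $m>0$. By Proposition~\ref{p:formal} an expansion exists, and \eqref{close} implies \eqref{main}. Let $K'$ be a compact neighborhood of $K$ near which the expansion is defined, and use the coordinates of Lemma~\ref{l:coord}. By Proposition~\ref{p:nonlin} it suffices to prove that, for small $\eps$,
\begin{equation}\label{key}
\|w\|\leq C\eps^{-2}\|Pw\|\qquad\text{for all $w\in C_c^\infty$ supported in $K'$.}
\end{equation}

Since $d=1$, \eqref{pos} holds for all $\eta$. We fix $\lambda$ with $8\lambda c_0^2>C_0^2$. Then, for some $c>0$,
\begin{equation}\label{coer}
\cC(\pa_yw)\geq c\,|\pa_yw|^2\qquad\text{on }K' .
\end{equation}
All coefficients on the right-hand side of \eqref{mult} are bounded uniformly in $\eps$, and $\|Mw\|\leq C(\|\pa_yw\|+\|w\|+\|Dw\|)$. So Young's inequality gives
$$
\|\pa_yw\|\leq C\big(\eps^{-2}\|Pw\|+\|w\|+\|Dw\|\big).
$$
On the other hand, integrating by parts in $(Pw,w)$ gives
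$$
\|Dw\|\leq C\big(\|Pw\|+\|w\|+\eps\|\pa_yw\|\big).
$$
Hence, for small $\eps$,
\begin{equation}\label{grad}
\|\pa_yw\|+\|Dw\|\leq C\big(\eps^{-2}\|Pw\|+\|w\|\big).
\end{equation}

If \eqref{key} fails, there are $\eps_n\to0$ and $w_n$ supported in $K'$ with $\|w_n\|=1$ and $\eps_n^{-2}\|Pw_n\|\to0$. By \eqref{grad} and Lemma~\ref{l:W}, Proposition~\ref{p:compact} applies. It gives $\|w_n\|\to0$, a contradiction.
\end{proof}

\subsection{Multidimensional case}

In the last proof the dimension mattered only for the existence of comoving coordinates and for \eqref{coer}.

\begin{theorem}\label{th:multi}
Let $d\geq2$, assume \eqref{A} and \eqref{N} with $I\subset(0,\infty)$, and let $\phi$ be a smooth solution of \eqref{Wh} on an open set $\Omega$.
\begin{enumerate}
\item Every point of $\Omega$ has a compact neighborhood $K$ on which the conclusions of Theorem~\ref{th:1d} hold.
\item Assume that $\Omega$ is convex and that $\Omega$ and $\phi$ are invariant under spatial rotations. Then these conclusions hold on every invariant compact set $K\subset\Omega$, for every invariant expansion, with invariant solutions $u^\eps$.
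\end{enumerate}
\end{theorem}

For $f(u)=u^\ell$, the function $J$ is a multiple of $m^{2/(\ell-1)}$. Equation \eqref{Wh} then describes potential flows of a relativistic fluid with squared sound speed $(\ell-1)/(\ell+3)$, as in \cite{SWZ}. So every smooth flow of this kind without vacuum is locally the high-frequency limit of real solutions of the defocusing wave equation, in spite of Lebeau's instability.

\begin{proof}
For the first claim we take local comoving coordinates with $y=0$ at the given point, and $\lambda=0$. By \eqref{pos}, inequality \eqref{coer} holds where $|y|\leq c_0/(2C_0)$. We choose $K$ and $K'$ inside this region.

For the second claim we take the global coordinates of Lemma~\ref{l:coord} and an invariant $K'$. By Proposition~\ref{p:nonlin} we only need \eqref{key} for invariant $w$. For those, $\pa_yw$ is parallel to $y$, so that \eqref{pos} gives \eqref{coer} when $8\lambda c_0^2>C_0^2$.

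In both cases the rest of the proof of Theorem~\ref{th:1d} is unchanged.
\end{proof}

\subsection{Localized modulations on the whole line}

A solution given by Theorem~\ref{th:1d} cannot be glued to exact periodic waves by truncating its Cauchy data, since the truncation error would be amplified. A separate estimate is needed to reach spatial infinity.

\begin{theorem}\label{th:line}
Let $d=1$, and assume \eqref{A} and \eqref{N} with $I\subset(0,\infty)$. Let $\phi$ be a smooth solution of \eqref{Wh} on $(T_-,T_+)\times\R$ that is affine on each of the sets $\{\pm x>R\}$, and assume that $W$ is strictly hyperbolic with respect to $t$. Let $K=[T_1,T_2]\times\R$ with $T_-<T_1<T_2<T_+$. Then for all sufficiently small $\eps$ there is a smooth solution $u^\eps$ of \eqref{KG} on $K$ satisfying \eqref{main}. More precisely, for any localized expansion on a larger strip, one may choose $u^\eps$ so that \eqref{close} holds.
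\end{theorem}

The waves at $+\infty$ and $-\infty$ may differ. For $f(u)=u^\ell$ the hyperbolicity assumption always holds, since $\dot J>0$. The theorem then applies to all smooth data with $\omega>|k|$ and $(\omega,k)$ constant near $\pm\infty$, for as long as the solution of Whitham's system stays smooth with $\omega>|k|$.

We first treat unmodulated waves. We combine the Bloch transform with the averaging over complex circles that underlies the Malgrange--Ehrenpreis theorem.

\begin{lemma}\label{l:per}
Let $d=1$, let $\phi$ be affine with $m>0$, let $q_0$ be smooth and $1$-periodic, and let $T>0$. There is $N_0$ such that, for small $\eps$ and all $v\in C_c^\infty(\{|t|<T\})$,
$$
\|v\|_{H^1}\leq\eps^{-N_0}\big\|\big(\eps^2\Box+q_0(\phi/\eps)\big)v\big\| .
$$
\end{lemma}

\begin{proof}
By the energy inequality $\|v\|_{H^1}\leq C\|\Box v\|$, so it suffices to bound $\|v\|$. After a translation, $\phi=\omega t-kx$ with $|k|<|\omega|$. We use the variables $\theta=\phi/\eps$ and $\xi=(\omega x-kt)/\eps$, for which $t=\eps(\omega\theta+k\xi)/m$. We have to bound $v$ in terms of $F=(\pa_\theta^2-\pa_\xi^2+q_0/m)v$. The Bloch transform
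$$
\check v(\theta;\sigma,\eta)=\sum_{j\in\Z}\int_\R e^{-i\sigma(\theta+j)-i\eta\xi}\,v(\theta+j,\xi)\,d\xi
$$
is entire in $(\sigma,\eta)$. It is a multiple of an isometry into $L^2((0,1)\times(-\pi,\pi)\times\R)$, and
$$
\big((\pa_\theta+i\sigma)^2+\eta^2+q_0/m\big)\check v=\check F .
$$

Let $\Delta(\eta)$ be the trace of the monodromy matrix of $\psi''+(\eta^2+q_0/m)\psi=0$. In the variables $(\psi,\psi'/(1+|\eta|))$, the propagators of this equation over $[0,1]$ are bounded by $Ce^{|\operatorname{Im}\eta|}$. Moreover $\Delta(\eta)-2\cos\eta\to0$ as $|\eta|\to\infty$ in any horizontal strip; see \cite{MW}. By Duhamel's formula and Cramer's rule, when $\operatorname{Im}\sigma$ and $\operatorname{Im}\eta$ are bounded,
\begin{equation}\label{cramer}
|2\cos\sigma-\Delta(\eta)|\ \|\check v(\cdot;\sigma,\eta)\|_{L^2(0,1)}\leq C\,\|\check F(\cdot;\sigma,\eta)\|_{L^2(0,1)} .
\end{equation}

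For real $(\sigma,\eta)$ and complex $\tau$, set $\sigma_\tau=\sigma+\tau\omega/m$, $\eta_\tau=\eta+\tau k/m$ and $g(\tau)=2\cos\sigma_\tau-\Delta(\eta_\tau)$. These functions $g$ are bounded by a common constant $C_1$ on $\{|\tau|\leq3\}$. Any sequence of them has a subsequence that converges locally uniformly to a function of the same form, possibly with $\Delta$ replaced by $2\cos$. No such limit vanishes identically, because $|k|<|\omega|$ and so the first cosine dominates along the imaginary axis. Hence $\max_{|\tau|\leq1/2}|g|\geq c_1>0$, uniformly in $(\sigma,\eta)$.

Let $A(r)$ be the mean of $\log(|g|/C_1)$ over $\{|\tau|=r\}$. The Poisson kernel of the unit disc is at least $1/3$ at points with $|\tau|\leq1/2$. So subharmonicity gives $A(1)\geq-N_1$, where $N_1=3\log(C_1/c_1)$. Since $A$ is convex in $\log r$ and $A(e)\leq0$, we deduce $A(\eps)\geq-N_1+N_1\log\eps$.

The function $\tau\mapsto\log\|\check v(\cdot;\sigma_\tau,\eta_\tau)\|_{L^2(0,1)}$ is subharmonic too. By \eqref{cramer} and Jensen's inequality,
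$$
\|\check v(\cdot;\sigma,\eta)\|_{L^2(0,1)}^2\leq C\eps^{-2N_1}\,\frac1{2\pi\eps}\int_{|\tau|=\eps}\|\check F(\cdot;\sigma_\tau,\eta_\tau)\|^2_{L^2(0,1)}\,|d\tau| .
$$
Now $\check F(\cdot;\sigma_\tau,\eta_\tau)$ is the value at $(\sigma,\eta)$ of the Bloch transform of $e^{-i\tau t/\eps}F$. The factor $e^{-i\tau t/\eps}$ is bounded on $\supp F$ when $|\tau|=\eps$. Integrating in $(\sigma,\eta)$ gives $\|v\|\leq C\eps^{-N_1}\|F\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:line}]
By Propositions~\ref{p:formal} and~\ref{p:nonlin}, it suffices to prove \eqref{apriori} for a localized expansion, on a slightly larger closed strip $K'$. We enlarge $R$ so that $\cU=U(m,\theta)$ for $|x|>R$. The coordinates of Lemma~\ref{l:coord} are affine on $\{\pm x>R\}$, with $\pa_xy>0$. So there is $Y>0$ such that, in $K'$, $\pm y\geq Y$ implies $\pm x>R$. In these two regions $\gamma=\gamma^{11}$ is constant and $\beta=B=0$.

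Let $w\in C_c^\infty$ be supported in $K'$ and extended by zero. We write $|w|_r$ for its $L^2$ norm on $\{|y|\leq r\}$, and set
$$
r_0=Y+2,\qquad X(w)=|w|_{r_0}+|Dw|_{r_0}+|\pa_yw|_{r_0} .
$$
We apply Lemma~\ref{l:per} to $\chi_\pm(y)w/\mu$, where $\chi_\pm=0$ for $\pm y\leq Y$ and $\chi_\pm=1$ for $\pm y\geq Y+1$. Taking $N_0\geq1$, we get
\begin{equation}\label{ext}
\|w\|_{H^1}\leq C\eps^{-N_0}\big(\|Pw\|+X(w)\big).
\end{equation}

Next we use \eqref{mult} with a bounded function $h$ such that $h'>0$ everywhere, $h=ye^{\lambda y^2}$ for $|y|\leq Y$, and $h'=y^{-2}$ for $|y|\geq Y+1$. For $\lambda$ large, \eqref{coer} holds on $K'\cap\{|y|\leq Y+1\}$. On $\{\pm y\geq Y+1\}$, the integrand on the right-hand side of \eqref{mult} is
$$
2\gamma\big(y^{-2}(\pa_yw)^2-y^{-3}w\,\pa_yw\big).
$$
If $\tilde w$ vanishes for $|y|\leq Y+1$, then $\int y^{-4}\tilde w^2=\frac23\int y^{-3}\tilde w\,\pa_y\tilde w$. Applying this to a truncation of $w$, we obtain on each of the two regions the Hardy inequality
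$$
\|y^{-2}w\|_{L^2(\pm y\geq Y+1)}\leq\tfrac23\|y^{-1}\pa_yw\|_{L^2(\pm y\geq Y+1)}+C|w|_{r_0} .
$$
Since $\frac23<1$, identity \eqref{mult} yields, for every $r\geq r_0$,
\begin{equation}\label{loc1}
|\pa_yw|_r^2\leq C_r\big(\eps^{-2}\|Pw\|\,\|w\|_{H^1}+|w|_{r_0}^2+|Dw|_{r_0}^2\big).
\end{equation}
We also have
\begin{equation}\label{loc2}
|w|_r\leq C_r\big(|w|_{r_0}+|\pa_yw|_r\big),\qquad|Dw|_r\leq C_r\big(\|Pw\|+|w|_{r+1}+\eps|\pa_yw|_{r+1}\big).
\end{equation}
The first bound follows by integrating in $y$, and the second by pairing $Pw$ with $\chi(y)^2w$ for a cutoff $\chi$.

We claim that $X(w)\leq\eps^{-N_0-3}\|Pw\|$ for small $\eps$. Otherwise there are $\eps_n\to0$ and $w_n$ with $X(w_n)=1$ and $\|Pw_n\|\leq\eps_n^{N_0+3}$. By \eqref{ext}, the first term on the right-hand side of \eqref{loc1} tends to $0$. By \eqref{loc1} and \eqref{loc2}, the functions $w_n$, $Dw_n$ and $\pa_yw_n$ are bounded in $L^2_{\rm loc}$. A solution of $W\alpha=0$ supported in $K'$ vanishes, by uniqueness in the Cauchy problem for $W$. So Proposition~\ref{p:compact} gives $|w_n|_{r_0+1}\to0$. Then $|Dw_n|_{r_0}\to0$ by \eqref{loc2}, and $|\pa_yw_n|_{r_0}\to0$ by \eqref{loc1}. This contradicts $X(w_n)=1$.

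The claim and \eqref{ext} give \eqref{apriori} with $N=2N_0+3$.
\end{proof}

\section{Conclusions and remarks}

For the one-dimensional Klein--Gordon equation, smooth solutions of the averaged equation describe exact solutions whether or not the underlying waves are stable. Instability affects the robustness of these solutions, but not their existence. We leave three questions open.

The first concerns large domains in dimension $d\geq2$ without symmetry, and spatially periodic solutions when $d=1$. Heuristically, \eqref{coer} says that wave packets leave the domain along the phase fronts. In these two settings they may be trapped, and we then expect \eqref{apriori} to fail for exceptional values of $\eps$. We do not know whether the conclusion of Theorem~\ref{th:1d} can fail as well.

The second concerns critical points of the period function, which \eqref{A} excludes. There the averaged equation may change type, and the kernels in Lemma~\ref{l:kernel} become larger.

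Finally, we have used that the squared transverse frequency enters \eqref{P} as the spectral parameter of a Hill operator. It would be interesting to find a substitute for this structure for equations of Korteweg--de Vries type, for lattices, or for water waves.

\end{document}
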